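# Sorting entropy: a deterministic sparse Walsh–Hadamard transform in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes a $k$-sparse approximation of the Walsh–Hadamard transform of a vector of length $N$ in time $k(\log N)^{O(1)}$. Its queries are non-adaptive, and its $\ell_1$ error is within a factor $1+\epsilon$ of optimal. This settles a problem left open by Cheraghchi and Indyk, whose algorithm takes time $k^{1+\alpha}(\log N)^{O(1/\alpha)}$. We also construct $k(\log N)^{O(1)}$ explicit rows of the Hadamard matrix from which linear programming recovers every vector with the $\ell_2/\ell_1$ guarantee.

Both results follow the route from expansion to an $\ell_1$ restricted isometry property found by Berinde, Gilbert, Indyk, Karloff and Strauss. A weak form of expansion suffices for this route. We construct weak expanders from linear maps by running a kind of sorting network on the entropy of the coordinates.

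## 1. Introduction

In many uses of sparse recovery the designer cannot choose the measurements freely, because only Fourier coefficients are available. We study this situation over the Boolean cube. Let $\mathbb F=\mathbb F_2$ and $N=2^n$, and index the entries of $x\in\mathbb R^N$ by $\mathbb F^n$. The *Walsh–Hadamard transform* of $x$ is
$$\hat x(t)=\sum_{f\in\mathbb F^n}(-1)^{t\cdot f}x(f).$$
Let $x_{[k]}$ keep the $k$ entries of $x$ of largest magnitude, and put $\sigma_k(x)=\|x-x_{[k]}\|_1$. We wish to read few entries of $\hat x$ and output a vector $z$ close to $x$. The $\ell_1/\ell_1$ guarantee asks for $\|x-z\|_1\le C\sigma_k(x)$, and the $\ell_2/\ell_1$ guarantee asks for $\|x-z\|_2\le C\sigma_k(x)/\sqrt k$.

The transform is its own inverse up to scaling, so this is the problem of computing a sparse transform. It is also the problem of learning a function with a concentrated spectrum from queries [GL89, KM93]. At least $k$ queries are needed. Randomized algorithms achieve time $k(\log N)^{O(1)}$ (see [CI17]). Deterministic schemes have been sought in two ways.

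**Geometric approach.** A random set of $O(k\log^2k\log N)$ Hadamard rows has the Euclidean restricted isometry property (RIP), and so supports recovery by linear programming [CT06, HR16]. Explicit sampling sets based on pairwise separation have size quadratic in $k$, both over finite vector spaces [Mor17] and over cyclic groups [LN20]. Even for unrestricted matrices with $m$ rows, explicit RIP constructions reach only $k=m^{2/3-o(1)}$ [KüM26].

**Combinatorial approach.** Berinde, Gilbert, Indyk, Karloff and Strauss [BGIKS08] showed that lossless expansion amounts to a restricted isometry property in $\ell_1$, called RIP-1. From it they derived an $\ell_1$ uncertainty principle and LP decoding, and they added bit tests to decode in sublinear time. Cheraghchi and Indyk [CI17] observed that an expander sketch can be computed from $\hat x$ when the edges are given by *linear* maps. A linear version of the expanders of [GUV09] gave them time $k^{1+\alpha}(\log N)^{O(1/\alpha)}$.

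**The obstacle.** Cheraghchi and Indyk identify $k(\log N)^{O(1)}$ as the goal. They note that it would follow from explicit linear lossless expanders that are optimal up to polylogarithmic factors. Such expanders are not known. The linear extractors of [RRV02] can extract nearly all the entropy, but they then use a number of seeds that is superpolynomial in $\log N$.

Figure 1 compares the results.

| Paper | Deterministic | Queries | Decode time | Error |
|---|---|---|---|---|
| [CT06, HR16] | no | $k\log^2k\log N$ | LP | $\ell_2/\ell_1$ |
| [CI17] | no | $k\log^cN$ | $k\log^cN$ | $\ell_1/\ell_1$ |
| [CI17] | yes | $k^{1+\alpha}\log^{c/\alpha}N$ | $k^{1+\alpha}\log^{c/\alpha}N$ | $\ell_1/\ell_1$ |
| Theorem 2 | yes | $k\log^cN$ | LP | $\ell_2/\ell_1$ |
| Theorem 3 | yes | $k\log^cN$ | $k\log^cN$ | $\ell_1/\ell_1$ |

*Figure 1. Recovery from Walsh–Hadamard queries. The constant $c$ varies from row to row.*

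### 1.1. Our results

We reach time $k(\log N)^{O(1)}$ without constructing lossless expanders. We allow the expansion to fall short by a factor polynomial in $n$, and we recover that factor in the decoder. Most of the work lies in the following construction.

**Theorem 1.** *There is an integer $\Lambda=n^{O(1)}$ with the following property. For every $0\le\kappa\le n$, one can construct in time $n^{O(1)}$ a list $\mathcal A$ of at most $\Lambda$ linear maps $\mathbb F^n\to\mathbb F^\kappa$ such that*
$$\mathbb E_{h\in\mathcal A}|h(S)|\ge |S|/\Lambda\qquad\text{for all }S\subseteq\mathbb F^n\text{ with }|S|\le2^\kappa .$$

Without linearity such graphs are essentially dispersers, for which nearly optimal explicit constructions exist [TaS02, TUZ07]. Those constructions draw seeds from the input, which destroys linearity.

Weak expansion gives a form of RIP-1 with distortion $\Lambda$. Splitting each bucket into $n^{O(1)}$ cells turns it into an uncertainty principle with a small constant. Doing so at every scale gives LP decoding.

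**Theorem 2.** *For every $1\le k\le N$ one can construct, in time $kn^{O(1)}$, a set $\Omega\subseteq\mathbb F^n$ of size $kn^{O(1)}$ with the following property. Let $x\in\mathbb R^N$, and suppose $|y(t)-\hat x(t)|\le\zeta$ on $\Omega$. If $z$ minimizes $\|z\|_1$ subject to $|y(t)-\hat z(t)|\le\zeta$ on $\Omega$, then*
$$\|x-z\|_2\le5\sigma_k(x)/\sqrt k+n^{O(1)}\zeta .$$

Our main result is the fast algorithm. As in [CI17], the input has finite precision.

**Theorem 3.** *Let $1\le k\le N$ and $0<\epsilon\le1$, and suppose the entries of $\hat x$ are integers of magnitude at most $2^b$. There is a deterministic algorithm that makes $k(n/\epsilon)^{O(1)}$ non-adaptive queries to $\hat x$, runs in time $k((n+b)/\epsilon)^{O(1)}$, and outputs a $k$-sparse $z$ with*
$$\|x-z\|_1\le(1+\epsilon)\sigma_k(x).$$

In the appendix we give a fast decoder with Euclidean error.

**Theorem 4.** *Given $k$ and a bound $A\ge\|x\|_1$, a deterministic algorithm finds $z$ with $\|x-z\|_2\le A/\sqrt k$, using $kn^{O(1)}$ non-adaptive queries and real arithmetic operations.*

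By Parseval's identity, a function on the cube with spectral norm at most $A\ge1$ can therefore be learned deterministically to mean squared error $\epsilon\le1$ in $(A^2/\epsilon)n^{O(1)}$ operations.

**Techniques and sources.** To prove Theorem 1 we change coordinates so that the entropy of a random point of $S$ moves to the first $\kappa$ of them.

- The basic step moves a little entropy into the first half of a block, using a constant number of maps. It is an entropy version of the linear somewhere condenser of Li and Zhong [LZ24], which combines dimension expanders with the polynomial Freiman–Ruzsa theorem.
- We amplify this step by a recursion modeled on polar codes [Ari09].
- The steps make errors at every scale, and we cannot afford to branch separately for each scale. We correct all scales at once with a shared choice, in a scheme inspired by the sorting network of [AKS83].

The decoders use the bit tests and multiscale noise reduction of [GSTV07, BGIKS08] and the polynomial hashing of [DeV07].

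## 2. Weak expanders and RIP-1

### 2.1. Preliminaries

Logarithms are to base 2, and *explicit* means computable in time polynomial in the dimension. We write $H$ for Shannon entropy. The *deficiency* of a random variable $Z$ on $\mathbb F^w$ is $\operatorname{def}(Z)=w-H(Z)$. It does not increase when coordinates are deleted.

The *Ruzsa distance* is
$$d[A;B]=H(A'+B')-\tfrac12H(A)-\tfrac12H(B),$$
where $A',B'$ are independent copies of $A,B$. It satisfies the triangle inequality and the bound $|H(A)-H(B)|\le2d[A;B]$ (see [GGMT25]). Let $U_V$ be uniform on a subspace $V$. If $\dim V=\dim V'$, then $d[U_V;U_{V'}]=\dim(V+V')-\dim V$.

We use two published theorems.

**Entropic Freiman–Ruzsa theorem** [GGMT25]. *For any random variables $A,B$ on $\mathbb F^m$ there is a subspace $V$ with $d[A;U_V]+d[B;U_V]\le11\,d[A;B]$.*

**Dimension expanders** ([BY13]; see [DW10] for the reduction from monotone expanders). *There are constants $d_0$ and $c_0>0$ such that for every large $m$ there are explicit $m\times m$ matrices $T_1,\dots,T_{d_0}$ over $\mathbb F$ with $\dim(V+\sum_iT_iV)\ge(1+c_0)\dim V$ whenever $\dim V\le m/2$.*

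We need the second theorem in a symmetric form.

**Claim 5.** *There are constants $d$ and $c_1>0$ such that for every $m$ there are explicit invertible matrices $\phi_1=I,\phi_2,\dots,\phi_d$ satisfying, for all subspaces $V\subseteq\mathbb F^m$,*
$$\sum_j\bigl(\dim(V+\phi_jV)-\dim V\bigr)\ge c_1\min(\dim V,\ m-\dim V).$$

*Proof.* For bounded $m$, take all invertible matrices. For large $m$, write each $T_i$ as a sum of two unitriangular matrices and a diagonal matrix $E$. If $E\ne I$, write $E=P+(P+E)$, where $P$ is the cyclic shift. Both terms are invertible. The resulting summands give the inequality for $\dim V\le m/2$.

Now add their transposes. For invertible $\phi$,
$$\dim(V+\phi V)-\dim V=\dim(V^\perp+\phi^{\mathsf T}V^\perp)-\dim V^\perp,$$
which handles $\dim V>m/2$. ∎

### 2.2. Halving

**Lemma 6.** *There are constants $D$ and $0<c\le1/4$ such that for every $m$ there is an explicit list $\Pi_m$ of $D$ invertible linear maps of $\mathbb F^{2m}$ with the following property. Let $Z=(X,Y)$ be a random variable on $\mathbb F^m\times\mathbb F^m$. Put $H_x=H(Y\mid X=x)$ and*
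$$g=\mathbb E_{\pi\in\Pi_m}H(\text{first half of }\pi Z)-\tfrac12H(Z).$$

1. *If $H_x\le m/2$ for all $x$, then $g\ge cH(Z)$.*
2. *In all cases, $g\ge c\operatorname{def}(Z)-m\Pr_x[H_x<m/2]$.*
3. *If $|H_x-H(Y\mid X)|\le e$ for all $x$, then $g\ge c\min(H(Z),\operatorname{def}(Z))-e$.*

*Proof.* For each $j\le d$, the list contains the three maps that send $(X,Y)$ to
$$(X,Y),\qquad (Y,X),\qquad (X+\phi_jY,\,Y).$$
Let $\lambda=H(Z)/2$. We show that for an absolute constant $C\ge2$,
$$|H(Y\mid X)-\lambda|+\mathbb E_x\min(H_x,m-H_x)\le Cg.\tag{2.1}$$
The three assertions then follow with $c=1/(2C)$. For the second, use $\min(H_x,m-H_x)\ge m-H_x-m\mathbf 1[H_x<m/2]$.

Write the entropies of $X$, $Y$ and $X+\phi_jY$ as $\lambda+a$, $\lambda+b$ and $\lambda+b_j$. Any two of these variables determine $Z$, so any two of $a,b,b_j$ have a nonnegative sum. Hence each has magnitude at most $a+b+b_j$. Since $\sum_j(a+b+b_j)=3dg$, each has magnitude at most $g':=3dg$. In particular $H(Y\mid X)=\lambda-a$ and $H(X\mid Y)=\lambda-b$ are within $g'$ of $\lambda$.

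The next step follows the entropic Balog–Szemerédi–Gowers argument of [Tao10]. Let $A_y$ be the law of $X$ given $Y=y$, and let $B_x$ be the law of $Y$ given $X=x$. Given $(X,Y)=(x,y)$, draw $X'\sim A_y$ and $Y'\sim B_x$ independently. Then $(X',Y)$ and $(X,Y')$ have the law of $Z$, and
$$H(X,Y,X',Y')\ge4\lambda-2g'.$$
Consider
$$P=(X'+\phi_jY,\ X+\phi_jY,\ X+\phi_jY'),\qquad Q=(X',Y').$$
Each of $P$ and $Q$ determines $X'+\phi_jY'$, and together they determine $X,Y,X',Y'$. By submodularity,
$$H(X'+\phi_jY')\le H(P)+H(Q)-H(P,Q)\le\lambda+7g'.$$
Conditioning on $(X,Y)$ cannot increase the left side. Thus $\delta_j=d[A_y;\phi_jB_x]$ satisfies $\mathbb E_{x,y}\delta_j\le8g'$.

Fix $(x,y)$, and let $V$ be the subspace that the Freiman–Ruzsa theorem gives for $A_y$ and $B_x$. Then $|H_x-\dim V|\le22\delta_1$. The triangle inequality gives
$$\dim(V+\phi_jV)-\dim V\le d[U_V;A_y]+\delta_j+d[\phi_jB_x;\phi_jU_V]\le11\delta_1+\delta_j .$$
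By Claim 5,
$$\min(H_x,m-H_x)\le22\delta_1+c_1^{-1}\sum_j(11\delta_1+\delta_j).$$
Taking expectations proves (2.1). ∎

### 2.3. Concentrating entropy and deficiency

Repeated halving gathers a small amount of entropy, or a small deficiency, into a few coordinates.

**Lemma 7.** *There is a constant $0<\gamma\le1$ such that the following holds. Let $w=2^\ell m$, and let $r$ be an integer with $2^{-\gamma\ell}w\le r\le w$. For each statement below there is an explicit list of $D^\ell$ invertible linear maps $\pi$ of $\mathbb F^w$ that satisfies it for all $Z$.*

*(a) If $Z$ takes at most $2^{m/2}$ values, then*
$$\mathbb E_\pi H(Z\mid\text{first }r\text{ coordinates of }\pi Z)\le2^{-\gamma\ell}H(Z).$$

*(b) If every value of $Z$ has probability at most $2^{m/4-w}$, then*
$$\mathbb E_\pi\operatorname{def}(\text{first }w-r\text{ coordinates of }\pi Z)\le2^{-\gamma\ell}\operatorname{def}(Z)+O(w^22^{-m/4}).$$

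*Proof.* Start with one block of length $w$. At each of $\ell$ levels, choose one of the $D$ maps of Lemma 6 at random, apply it to every block, and cut every block in half. Label the halves of block $\tau$ by $\tau0$ and $\tau1$.

Let $u_\tau$ be the entropy of block $\tau$ given all earlier coordinates, averaged over the choices. Let $v_\tau$ be the length of the block minus $u_\tau$. Invertible maps on earlier blocks do not change the conditioning, so
$$u_\tau=u_{\tau0}+u_{\tau1},\qquad v_\tau=v_{\tau0}+v_{\tau1}.$$
Define $\gamma$ by $2^{-\gamma}=\exp(-c^2/8)$. For $i\in\{0,1\}$, let $\Sigma_i$ be the set of strings in $\{0,1\}^\ell$ with at least $(1/2+c/4)\ell$ bits equal to $i$. By Hoeffding's inequality, the blocks in $\Sigma_i$ have total length at most $2^{-\gamma\ell}w\le r$.

*Part (a).* We may assume $H(Z)>0$. Apply Lemma 6(1) given each value of the earlier coordinates. This yields $u_{\tau0}\ge(1/2+c)u_\tau$. So $u_\tau/H(Z)$ defines a distribution on $\{0,1\}^\ell$ in which each bit is 0 with conditional probability at least $1/2+c$. Coupling with independent bits and using Hoeffding's inequality gives
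$$\sum_{\tau\notin\Sigma_0}u_\tau\le2^{-\gamma\ell}H(Z).$$
Move the blocks of $\Sigma_0$ to the front. By the chain rule, the entropy of $Z$ given these blocks is at most this sum.

*Part (b).* We may assume $\operatorname{def}(Z)>0$. Consider a block of length $2m'\ge2m$ whose first half ends at position $p$. Except with probability $2^{-m/4}$, the first $p$ coordinates take a value of probability at least $2^{-p-m/4}$. Given such a value, each value of the next $m'$ coordinates has probability at most $2^{m/2-m'}\le2^{-m'/2}$. Lemma 6(2) therefore gives
$$v_{\tau1}\ge(1/2+c)v_\tau-m'2^{-m/4}.$$
Call $\tau$ *exceptional* if $v_{\tau1}<(1/2+c/2)v_\tau$. An exceptional block has $v_\tau\le(2/c)m'2^{-m/4}$, so the exceptional blocks of all levels have total weight $O(\ell w2^{-m/4})$.

By the argument of part (a), the strings outside $\Sigma_1$ with no exceptional prefix have total weight at most $2^{-\gamma\ell}\operatorname{def}(Z)$. Move the blocks of $\Sigma_1$ to the back. Removing conditioning does not decrease entropy, so the other blocks have joint deficiency at most $\sum_{\tau\notin\Sigma_1}v_\tau$. ∎

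### 2.4. Sorting

We now treat a source whose entropy and deficiency are both large.

**Proposition 8.** *There is a constant $0<\theta\le1/2$ such that the following holds for every large power of two $\nu$. There is an explicit list of at most $\nu$ linear maps $\mathbb F^{2\nu}\to\mathbb F^\nu$ such that every $S$ of size $2^\nu$ satisfies $|h(S)|\ge2^{\nu-\nu^{1-\theta}}$ for some $h$ in the list.*

*Proof.* Fix a constant $\ell$ with $2^{-\gamma\ell}\le1/1000$, and put $\eta=2^{-\ell-6}$.

**The tree.** We build a tree whose nodes are coordinate systems on $\mathbb F^{2\nu}$. It has one round for each $w=\nu,\nu/2,\dots,\nu/2^T$, where $T=\lfloor\theta\log\nu\rfloor$. A round consists of a constant number of *moves*, described below. Each move has a constant number of options, including doing nothing. The options do not depend on $S$, and the constants do not depend on $\theta$. Each node contributes to our list the map that outputs its first $\nu$ coordinates.

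The moves act on intervals of coordinates. Their endpoints and cut points will all be multiples of $\nu/2^{T+O(1)}$, and we call these multiples *grid positions*. The number $Q$ of pairs (node, grid position) is $2^{O(T+1)}$. Choose $\theta$ so small that $Q\le\nu^{1/3}$.

**Regularization.** Each pair (node, $p$) gives a linear map, which outputs the first $p$ coordinates. Classify the points of $S$ by the values $\lambda=\lfloor\log(\text{size of the fiber in }S)\rfloor$ for all $Q$ maps. The largest class $S_1$ has size at least $|S|(\nu+1)^{-Q}$.

For a map with value $\lambda$ on this class, at most $|S|2^{-\lambda}$ fibers meet $S_1$. Repeatedly delete from $S_1$ any fiber, of any of the maps, that has fewer than $2^\lambda|S_1|/(2Q|S|)$ remaining points. At most half of $S_1$ is deleted.

We obtain a set $S'$ and a number $e=O(Q\log\nu)$ such that $|S'|\ge2^{\nu-e}$, and the nonempty fibers of each map in $S'$ have sizes within a factor $2^e$ of one another. Note that $e=o(w)$ in every round.

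Let $X$ be uniform on $S'$. At a given node, let $F(p)$ be the entropy of the first $p$ coordinates of $X$. Regularity has the following consequence for grid positions $p<p'$.

> (R) Given any value of the first $p$ coordinates, every possible value of the coordinates in $(p,p']$ has probability within a factor $2^{2e}$ of $2^{-(F(p')-F(p))}$.

For $0\le r\le\nu$ define
$$G_+(r)=H(X)-F(\nu+r),\qquad G_-(r)=\nu-r-F(\nu-r),\qquad G=G_++G_- ,$$
and put $G(r)=0$ for $r>\nu$. Thus $G_+(r)$ is the entropy lying more than $r$ places to the right of the center, and $G_-(r)$ is the deficiency lying more than $r$ places to its left. Both are nonincreasing and vanish at $\nu$. Also $|G_+(0)-G_-(0)|\le e$. Our aim is to make $G(0)$ small.

**Central moves.** We show that a constant number of moves inside $(\nu-w,\nu+w]$ can achieve
$$G(0)\le2\eta w+2G(w)+e.\tag{2.2}$$
This already holds if $G_+(0)-G_+(w)\le\eta w$ or $G_-(0)-G_-(w)\le\eta w$. Suppose both fail. Call $(F(p')-F(p))/(p'-p)$ the *rate* of $(p,p']$. Then $(\nu,\nu+w]$ has rate more than $\eta$, and $(\nu-w,\nu]$ has rate less than $1-\eta$.

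Consider an interval of rate $\rho$ and length $\Omega(w)$. Apply Lemma 6(3) given each value of the earlier coordinates, using (R). Some map in the list gives the first half a rate of at least
$$\rho+2c\min(\rho,1-\rho)-o(1).$$
The rate of the second half drops by the same amount. The function $\rho\mapsto\rho+2c\min(\rho,1-\rho)$ is increasing, and its iterates from $\eta$ tend to 1.

On the right of the center, repeatedly apply this step and pass to the first half. On the left, pass to the second half. After a constant number $j$ of steps, with $w'=w/2^j$, the interval $(\nu,\nu+w']$ has rate at least $3/4$, and $(\nu-w',\nu]$ has rate at most $1/4$.

Exchange these two intervals. The one that moves left is conditioned on fewer coordinates than before, so $F(\nu)$ increases by at least $w'/2$. Throughout, $F(\nu)$ stays between the fixed numbers $F(\nu-w)$ and $F(\nu-w)+w$. Hence (2.2) holds after at most $2^{j+1}$ repetitions. These moves do not change $G(r)$ for any $r\ge w$.

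**Outer moves.** Let $a\in\{2w,w,w/2\}$, and suppose $G(0)\le5\eta w$. The move $M(a)$ acts at once at all scales $r\in\{a,4a,16a,\dots\}$ with $r<\nu$:

- it applies Lemma 7(a) to $(\nu+r/2,\nu+2r]$, with the cut at $\nu+r$;
- it applies Lemma 7(b) to $(\nu-2r,\nu-r/2]$, with the cut at $\nu-r$.

These intervals are disjoint. We use *the same index* in all the lists, so the move has only $D^\ell$ options.

The final block length in Lemma 7 is $m=3r/2^{\ell+1}\ge48\eta w$. The conditional entropy of a right interval and the conditional deficiency of a left interval are at most $G(0)\le5\eta w$. By (R), the hypotheses of Lemma 7 hold given each value of the earlier coordinates. Writing $G'$ for the values after the move, we get
$$\mathbb E\,G'(r)\le G(2r)+G(r/2)/1000+2^{-\Omega(w)}.$$
The value $G(0)$ does not change.

Define the potential
$$\Phi(a)=\sum_{i\ge0}64^i\,G(4^ia).$$
Summing the last inequality with these weights shows that some option achieves
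$$\Phi'(a)\le\Phi(2a)+\frac{G(a/2)+64\,\Phi(2a)}{1000}+1\le2\Phi(2a)+\frac{\eta w}{200}+1.\tag{2.3}$$

**One round.** We maintain $\Phi(w)\le\eta w$ at the start of round $w$. This holds for $w=\nu$, since $\Phi(\nu)=0$.

First make the central moves. They preserve $\Phi(w)$, and (2.2) gives $G(0)\le5\eta w$. Also $\Phi(4w)\le\Phi(w)/64$. Now make the moves $M(2w)$, $M(w)$ and $M(w/2)$, in that order. Three applications of (2.3) give
$$\Phi(w/2)\le\frac{8\eta w}{64}+7\Bigl(\frac{\eta w}{200}+1\Bigr)\le\frac{\eta w}2 ,$$
which is the invariant for the next round.

In the last round $w<2\nu^{1-\theta}$, so $\nu-F(\nu)\le G(0)\le5\eta w\le\nu^{1-\theta}$. The map $h$ of the final node satisfies $|h(S)|\ge2^{F(\nu)}$. ∎

**Corollary 9.** *For large $n$ and every $\kappa\le n$ there is an explicit list of $O(n^2)$ linear maps $\mathbb F^n\to\mathbb F^\kappa$ such that every $S$ with $|S|\le2^\kappa$ satisfies $|h(S)|\ge2^{-t_0}|S|$ for some $h$ in the list. Here $t_0=O(n^{1-\theta})$.*

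*Proof.* Losing at most a factor 2, assume $|S|=2^j$. We take the union of the lists for all $j\le\kappa$. Let $\nu\in[n,2n)$ be a power of two, and apply Proposition 8 to $S\times\mathbb F^{\nu-j}\times\{0\}\subseteq\mathbb F^{2\nu}$.

The image of this set has the form $h_1(S)+V$. Here $h_1$ is linear, $V$ is a subspace of dimension at most $\nu-j$, and both are determined by the map. So the image of $S$ in $\mathbb F^\nu/V$ has density at least $2^{-\nu^{1-\theta}}$. Compose with a linear surjection onto $\mathbb F^j$, which cannot decrease the density, and then embed $\mathbb F^j$ in $\mathbb F^\kappa$. ∎

### 2.5. Construction of the expanders

It remains to reduce the loss from $2^{t_0}$ to $n^{O(1)}$. We confine the loss to a short window of coordinates and recurse.

**Claim 10.** *Let $t=O(n^{1-\theta})$ and $r=\lceil n^{1-\gamma\theta/5}\rceil$. For large $n$ there are explicit lists of size $n^{O(1)}$ of*

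*(a) linear maps $\beta:\mathbb F^n\to\mathbb F^r$, such that $\mathbb E_\beta H(Z\mid\beta Z)\le1$ whenever $Z$ takes at most $2^t$ values;*

*(b) invertible linear maps $\alpha$ of $\mathbb F^\kappa$, for $r<\kappa\le n$, such that the first $\kappa-r$ coordinates of $\alpha Z$ have expected deficiency at most 1 whenever all values of $Z$ have probability at most $2^{t-\kappa}$.*

*Proof.* Apply Lemma 7 with $\ell=\lfloor(\theta/4)\log n\rfloor$, making $\lceil8/(\gamma\theta)\rceil$ independent applications. Each sets aside $O(n^{1-\gamma\theta/4})$ coordinates and contracts by a factor $O(n^{-\gamma\theta/4})$. In total at most $r/2$ coordinates are set aside, and the contraction is $O(n^{-2})$.

For (a), pad $Z$ with zeros to a length divisible by $2^\ell$. Make each application conditionally on the earlier outputs, which cannot enlarge the support. The map $\beta$ concatenates the outputs and pads them to length $r$.

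For (b), make each application to the coordinates that remain, after setting aside fewer than $2^\ell$ more for divisibility. The bound $2^{t-\text{dimension}}$ on probabilities survives the deletion of coordinates. The map $\alpha$ puts the coordinates that were set aside last.

In both cases the dimension is always at least $r/2$. The block length is therefore $\Omega(n^{1-\theta/2})\ge4t$, as Lemma 7 requires, and the additive errors are $o(1)$. ∎

*Proof of Theorem 1.* We construct, by induction on $n$, lists of size at most $Q(n)$ such that $\max_h|h(S)|\ge|S|/L(n)$ whenever $|S|\le2^\kappa$. We take $Q$ and $L$ nondecreasing. For bounded $n$, use all linear maps. Otherwise we may assume $2^{\kappa-1}<|S|\le2^\kappa$, since including the lists for smaller $\kappa$ multiplies the size by at most $n+1$.

While at least half of $S$ remains, use Corollary 9 to remove a piece of size at least $2^{-t_0-1}|S|$ on which some map of that list is injective. There are at most $2^{t_0+1}$ pieces. For some map $h_0$, the union $S_1$ of its pieces has size $\Omega(|S|/n^2)$. The fibers of $h_0$ in $S_1$ have size at most $2^{t_0+1}$.

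Let $X$ be uniform on $S_1$, and take $t=t_0+O(\log n)$. Given $h_0X$, the variable $X$ takes at most $2^t$ values. Each value of $h_0X$ has probability at most $2^{t-\kappa}$. Put $r'=\min(r,\kappa)$. By Claim 10 there are $\alpha,\beta$ in the lists such that
$$H(X\mid U,W)\le1,\qquad\operatorname{def}(U)\le1.$$
Here $U$ consists of the first $\kappa-r'$ coordinates of $\alpha h_0X$, and $W\in\mathbb F^{r'+r}$ consists of the other $r'$ coordinates together with $\beta X$. If $\kappa\le r$, we take $\alpha=I$, and $U$ is empty.

By Markov's inequality, at least $3/4$ of $S_1$ lies in fibers of $(U,W)$ of size at most 16.

Next let $p$ be the law of $U$. The variable $\log(2^{\kappa-r'}p(U))$ has mean at most 1. Its negative part has mean at most 1, because $y\log(1/y)\le1$. So its positive part has mean at most 2, and it exceeds 8 with probability at most $1/4$. Thus at least $3/4$ of $S_1$ lies in fibers of $U$ of size at most $2^{r'+8}$.

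Keep the points with both properties. Then keep one point from each fiber of $(U,W)$, and thin each fiber of $U$ to at most $2^{r'}$ points. This leaves a set $S_2$ with $|S_2|\ge2^{-13}|S_1|$.

The map $W$ identifies each fiber of $U$ in $S_2$ with a subset of $\mathbb F^{r'+r}$ of size at most $2^{r'}$. By induction, each such subset has a good map $h':\mathbb F^{r'+r}\to\mathbb F^{r'}$. By the pigeonhole principle, for one $h'$ the linear map $(U,h'W)$ into $\mathbb F^\kappa$ takes at least $|S_2|/(Q(2r)L(2r))$ values on $S_2$.

Our list contains these maps for all choices of $h_0,\alpha,\beta,h'$. Hence
$$Q(n)\le n^{O(1)}Q(2r),\qquad L(n)\le n^{O(1)}Q(2r)L(2r).$$
Since $2r\le n^{1-\gamma\theta/10}$, the logarithms of the successive dimensions form a geometric series. It follows that $Q(n)=n^{O(1)}$, and then that $L(n)=n^{O(1)}$. The construction time is polynomial for the same reason. Take $\Lambda=\lceil Q(n)L(n)\rceil$. ∎

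### 2.6. The RIP-1 property

For a power of two $s\le N$, let $\mathcal A_s$ be the list of Theorem 1 with $\kappa=\log s$. A fiber of $h\in\mathcal A_s$ is called a *bucket*. Let $x_B$ be the restriction of $x$ to $B$, and put
$$\|x\|_h=\sum_{\text{buckets }B\text{ of }h}\|x_B\|_\infty .$$
The next lemma is our counterpart of the implication from expansion to RIP-1 in [BGIKS08].

**Lemma 11.** *For every $x\in\mathbb R^N$, we have $\|x_{[s]}\|_1/\Lambda\le\mathbb E_{h\in\mathcal A_s}\|x\|_h\le\|x\|_1$.*

*Proof.* The upper bound is clear. For $\tau>0$, the set $S_\tau=\{f:|x_{[s]}(f)|>\tau\}$ has at most $s$ elements. Therefore
$$\mathbb E_h\|x\|_h\ge\int_0^\infty\mathbb E_h|h(S_\tau)|\,d\tau\ge\frac1\Lambda\int_0^\infty|S_\tau|\,d\tau=\frac{\|x_{[s]}\|_1}\Lambda.\qquad∎$$

## 3. LP decoding

### 3.1. The measurements

Let $q\ge2$ be a power of two. For $a\in\mathbb F_q$, put $P_a(f)=\sum_{i=1}^nf_ia^{i-1}$. This map is $\mathbb F$-linear in $f$, and two distinct indices agree under it for fewer than $n$ values of $a$.

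For $h\in\mathcal A_s$, regard $M=(h,P_a)$ as a linear map $\mathbb F^n\to\mathbb F^{\log(sq)}$, and call its fibers *cells*. Let $\Omega(s,q)$ consist of all points $t+M^{\mathsf T}u$, over all such $M$, all $u$, and all $t\in\{0,e_1,\dots,e_n\}$. Then
$$|\Omega(s,q)|\le(n+1)\Lambda sq^2.$$

Define the *cell sums* $y^t_j=\sum_{Mf=j}(-1)^{t\cdot f}x(f)$. They satisfy
$$\hat x(t+M^{\mathsf T}u)=\sum_j(-1)^{u\cdot j}y_j^t.\tag{3.1}$$
So for each $M$ and $t$, one fast transform of length $sq$ computes them from the queries.

Fix $h$, and let $B$ be the bucket of $f$. Let $\mu_a(f)$ be the sum of $|x(f')|$ over the other indices $f'$ in the cell of $f$ under $(h,P_a)$. Then
$$\mathbb E_a\,\mu_a(f)\le(n/q)\|x_B\|_1.\tag{3.2}$$
Let $\tilde x_h(f)$ be the average over $a$ of the sum $y^0$ of the cell of $f$. By (3.2),
$$|\tilde x_h(f)-x(f)|\le(n/q)\|x_B\|_1.\tag{3.3}$$

### 3.2. The uncertainty principle

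**Lemma 12.** *If $|\hat x|\le\zeta$ on $\Omega(s,q)$, then*
$$\|x_{[s]}\|_1\le\Lambda\bigl((n/q)\|x\|_1+\sqrt s\,\zeta\bigr).$$

*Proof.* Fix $h$, and choose an index of largest magnitude in each bucket. For each $a$, these indices lie in distinct cells, and there are at most $s$ of them. By (3.1) and Parseval's identity, $\sum_j(y^0_j)^2\le\zeta^2$. So the sums of these cells have total magnitude at most $\sqrt s\,\zeta$. Now (3.3) gives $\|x\|_h\le(n/q)\|x\|_1+\sqrt s\,\zeta$. Apply Lemma 11. ∎

The factor $\Lambda$ does not depend on $q$. This is why weak expansion suffices: increasing $q$ cancels the loss.

### 3.3. LP recovery

*Proof of Theorem 2.* For each power of two $s\le k$, let $q_s$ be the least power of two with
$$q_s\ge4\Lambda n\sqrt{(n+1)k/s}.$$
The union $\Omega$ of the sets $\Omega(s,q_s)$ has size $kn^{O(1)}$.

Let $v=z-x$, so that $|\hat v|\le2\zeta$ on $\Omega$. By Lemma 12, the $s$-th largest entry of $v$ has magnitude at most
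$$\frac1{\sqrt s}\Bigl(\frac{\|v\|_1}{4\sqrt{(n+1)k}}+2\Lambda\zeta\Bigr).$$
Use this bound for the ranks in $[s,2s)$, and sum the squares over the at most $n+1$ values of $s$. With $\Gamma=2\Lambda\sqrt{n+1}\,\zeta$, we obtain
$$\|v_{[k]}\|_2\le\frac{\|v\|_1}{4\sqrt k}+\Gamma.\tag{3.4}$$

Let $S$ be the support of $x_{[k]}$. Since $x$ is feasible,
$$\|x\|_1\ge\|x+v\|_1\ge\|x\|_1-2\sigma_k(x)+\|v\|_1-2\|v_S\|_1 .$$
By (3.4), $\|v_S\|_1\le\|v\|_1/4+\sqrt k\,\Gamma$. Hence $\|v\|_1\le4\sigma_k(x)+4\sqrt k\,\Gamma$. Finally, $\|v-v_{[k]}\|_2\le\|v\|_1/\sqrt k$, so
$$\|v\|_2\le\frac{5\|v\|_1}{4\sqrt k}+\Gamma\le\frac{5\sigma_k(x)}{\sqrt k}+6\Gamma.\qquad∎$$

## 4. Decoding in nearly linear time

We now prove Theorem 3. With a lossless expander one can estimate an entry by a median over the maps. Here most of the maps may be bad. We therefore identify a list of candidates first, and then choose maps that are good for that list.

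Since $\hat x$ is integral, the entries of $x$ are multiples of $1/N$, and $\|x\|_1\le N2^b$. Let $s$ and $q$ be the least powers of two with $s\ge k$ and $q\ge36\Lambda n^2/\epsilon$. Let $s'$ be the least power of two that is at least $\min(N,\Lambda sq^2)$. The algorithm queries $\Omega(s,q)\cup\Omega(s',q)$ and computes all cell sums of $x$.

The *bit test* of a cell returns the index whose $i$-th bit is 1 exactly when $y^{e_i}y^0<0$. If $|x(f)|>\mu_a(f)$, then $x(f)$ determines the signs of all these sums, and the test of its cell returns $f$.

The following procedure receives the cell sums of a residual $r$ whose entries are multiples of $1/N$.

> **Reduce**
>
> 1. Run the bit test on every cell of every $(h,P_a)$ with $h\in\mathcal A_s$. Let $L$ be the set of results. Set $L'=L$ and $v=0$.
> 2. While $L'\ne\emptyset$:
>    - find $h\in\mathcal A_{s'}$ maximizing $|h(L')|$;
>    - choose one index $f\in L'$ from each bucket of $h$ that meets $L'$;
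>    - for each chosen $f$, set $v(f)$ to $\tilde r_h(f)$, rounded to the nearest multiple of $1/N$, and remove $f$ from $L'$.
> 3. Return $v$.

**Lemma 13.** *The output satisfies $\|(r-v)_{[k]}\|_1\le(\epsilon/12)\|r\|_1$.*

*Proof.* Let $f\notin L$, and let $B$ be its bucket under any $h\in\mathcal A_s$. No bit test returned $f$, so (3.2) gives $|r(f)|\le(n/q)\|r_B\|_1$. Thus $\|r_{L^c}\|_h\le(n/q)\|r\|_1$ for every $h\in\mathcal A_s$. By Lemma 11, any $k$ entries of $r$ outside $L$ have total magnitude at most $(\Lambda n/q)\|r\|_1$.

Since $|L|\le s'$, each pass of step 2 removes at least a $1/\Lambda$ fraction of $L'$. There are therefore at most $\Lambda n$ passes. The indices chosen in one pass lie in distinct buckets. By (3.3), their estimates have total error at most $(n/q)\|r\|_1$, and rounding at most doubles this.

Altogether the error is at most $(3\Lambda n^2/q)\|r\|_1\le(\epsilon/12)\|r\|_1$. ∎

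*Proof of Theorem 3.* Start with $z=0$. In each iteration, run Reduce on $r=x-z$ and replace $z$ by $(z+v)_{[k]}$.

Put $u=z+v$ and $g=x-u=r-v$. Let $S$ and $T$ index the $k$ largest entries of $x$ and of $u$. Since $\|u_T\|_1\ge\|u_S\|_1$,
$$\|x_T\|_1\ge\|x_S\|_1-\|g_S\|_1-\|g_T\|_1 .$$
By Lemma 13 it follows that
$$\|x-u_T\|_1=\|g_T\|_1+\|x\|_1-\|x_T\|_1\le\sigma_k(x)+3\|g_{[k]}\|_1\le\sigma_k(x)+\frac\epsilon4\|r\|_1 .$$
After $R$ iterations,
$$\|x-z\|_1\le(1+\epsilon/2)\sigma_k(x)+4^{-R}N2^b .$$
Choose $R=O(n+b+\log(1/\epsilon))$ so that the last term is less than $\epsilon/(2N)$. If $\sigma_k(x)>0$, then $\sigma_k(x)\ge1/N$, and the required bound follows. If $\sigma_k(x)=0$, then $\|x-z\|_1<1/N$, which forces $z=x$.

It remains to bound the time. The cell sums of $r$ are those of $x$ minus those of $z$. Each of the $k$ entries of $z$ affects only $(n/\epsilon)^{O(1)}$ sums. There are $k(n/\epsilon)^{O(1)}$ cells, and each pass of step 2 evaluates at most $\Lambda$ maps on $L'$ and sorts the results. The residual always satisfies $\|r\|_1\le2\|x\|_1$, so all numbers have $O(n+b+\log(1/\epsilon))$ bits. The total time is $k((n+b)/\epsilon)^{O(1)}$. ∎

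## 5. Conclusion

For the sparse Walsh–Hadamard transform with the $\ell_1/\ell_1$ guarantee, randomness saves at most a polylogarithmic factor in time. The same holds for the number of Hadamard rows needed by LP decoding. The link between expansion and RIP-1 tolerates a polylogarithmic loss, and with that slack the expanders can be made both explicit and linear.

Several questions remain. Our exponent of $\log N$ is very large, because it depends on the constants of the dimension expander. Theorem 1 does not give lossless expanders. Our deterministic $\ell_2/\ell_1$ guarantee in terms of $\sigma_k(x)$ requires solving a linear program. Finally, the construction relies on the many automorphisms of $\mathbb F_2^n$, and it does not apply to cyclic groups.

## Appendix A. Decoding with Euclidean error

We prove Theorem 4, assuming $n\ge2$ and $A>0$. Let $K=kn^{O(1)}$ be a power of two, fixed at the end. If $K>N$, compute the full transform. Otherwise, for each power of two $s\le K$, query $\Omega(s,q)$, where $q$ is the least power of two with $q\ge n\sqrt{K/s}$. Put $\tau=3A/\sqrt K$.

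### A.1. One estimate for each map

For $h\in\mathcal A_s$ and $a\in\mathbb F_q$, form a vector $v_{h,a}$ as follows. Run the bit test on each cell. If the resulting index lies in that cell, give it the value $y^0$ of the cell. All other entries are zero.

Then $|v_{h,a}(f)-x(f)|\le\mu_a(f)$ for every $f$. This is clear if the cell of $f$ returns $f$. If it does not, then $v_{h,a}(f)=0$ and $|x(f)|\le\mu_a(f)$.

Let $v_h$ be the entrywise median of the vectors $v_{h,a}$. By (3.2) and Markov's inequality, $|v_h(f)-x(f)|\le3(n/q)\|x_B\|_1$, where $B$ is the bucket of $f$. Hence
$$\|v_h-x\|_h\le\sqrt s\,\tau.\tag{A.1}$$
The union $E$ of the supports of all the $v_h$ has size at most $JK$, where $J=4(n+1)n^2\Lambda$. These vectors are computed in $Kn^{O(1)}$ operations.

### A.2. Combining the estimates

For $z$ supported on $E$, define
$$\Delta=\Delta(z)=\max_{s}\ \max_{h\in\mathcal A_s}\ \|v_h-z\|_h/\sqrt s.$$

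**Lemma 14.** *With $P=\Lambda\sqrt{n+2+J}$, we have $\|x-z\|_2\le P(\Delta+\tau)$.*

*Proof.* By (A.1) and Lemma 11, the $s$-th largest entry of $x-z$ has magnitude at most $\Lambda(\Delta+\tau)/\sqrt s$ for each power of two $s\le K$. So the $K$ largest entries contribute at most $(n+1)\Lambda^2(\Delta+\tau)^2$ to $\|x-z\|_2^2$.

Every other entry has magnitude at most $\lambda=\Lambda(\Delta+\tau)/\sqrt K$. Those in $E$ contribute at most $JK\lambda^2$. Those outside $E$ are entries of $x$, and contribute at most $\lambda A\le\Lambda^2(\Delta+\tau)^2$. ∎

*Proof of Theorem 4.* Start with $z=0$, and repeat the following step while $\Delta>2\tau$. Take $s$ and $h$ attaining the maximum. In each bucket of $h$, choose an entry of $v_h-z$ of largest magnitude. Let $g$ carry the signs of these entries and be zero elsewhere. Replace $z$ by $z+\frac{\Delta}{2\sqrt s}g$.

The vector $g$ is supported on $E$, and $\|g\|_2^2\le s$. By (A.1), before the update we have
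$$\langle g,x-z\rangle\ge\sqrt s\,(\Delta-\tau)\ge\sqrt s\,\Delta/2 .$$
So the step decreases $\|x-z\|_2^2$ by at least $\Delta^2/4$. This exceeds $\tau^2$, and by Lemma 14 it is also at least $\|x-z\|_2^2/(9P^2)$. Initially $\|x-z\|_2\le A$, so the loop ends after $O(P^2\log K)$ steps. Each step takes $Kn^{O(1)}$ operations.

When the loop ends, Lemma 14 gives $\|x-z\|_2\le3P\tau=9PA/\sqrt K$. Since $P=n^{O(1)}$ does not depend on $K$, we may take $K$ to be the least power of two with $K\ge81P^2k$. Then $\|x-z\|_2\le A/\sqrt k$. ∎
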